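\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\rr{\mathbb{R}}
\def\cc{\mathbb{C}}
\def\one{\mathbf{1}}
\def\e{{\rm e}}
\def\i{{\rm i}}
\def\d{{\rm d}}
\def\G{\Gamma}
\def\cH{{\cal H}}
\def\cD{{\cal D}}
\def\cS{{\cal S}}
\def\cC{{\cal C}}
\def\cU{{\cal U}}
\def\cA{{\cal A}}
\def\ch{{\mathfrak h}}
\def\fM{{\mathfrak M}}
\def\fN{{\mathfrak N}}
\def\fP{{\mathfrak P}}
\def\fA{{\mathfrak A}}
\def\x{\langle x\rangle}
\def\tn{|\!|\!|}
\def\coinf{C_0^\infty}
\def\Dom{{\rm Dom}\,}
\def\Ran{{\rm Ran}\,}
\def\supp{{\rm supp}\,}
\def\slim{\mathop{\hbox{\rm s-lim}}}
\def\proof{\noindent{\bf Proof. }}
\def\qed{$\Box$\medskip}

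\begin{document}
\title{Completeness of asymptotic fields and return to equilibrium\\
for space-cutoff $P(\varphi)_2$ models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the massive $P(\varphi)_2$ model with a space cutoff, both in the vacuum and at positive temperature. The polynomial $P$ is bounded below and of degree at least $4$. The coupling constant and the temperature are arbitrary.

We prove that the incoming and outgoing asymptotic fields together generate the whole algebra of observables. At positive temperature this implies {\em return to equilibrium}: the Liouvillean has a simple eigenvalue at $0$, is absolutely continuous on the orthogonal of the KMS vector, and is unitarily equivalent to the free Liouvillean. At zero temperature it implies that no non-trivial operator on the bound states commutes with the scattering operator. The proof recovers the local fields from commutators of asymptotic fields concentrated near a light ray.
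\end{abstract}

\section{Introduction}
\subsection{Introduction}

At zero temperature, the large time behavior of a massive quantum field with a localized self-interaction is well understood. For the space-cutoff $P(\varphi)_2$ Hamiltonian, asymptotic fields were constructed by H\o egh-Krohn \cite{HK1}, and asymptotic completeness was proved by Derezi\'nski and G\'erard \cite{DG}. G\'erard and Panati \cite{GP1,GP2} extended this to an abstract class of Hamiltonians, which contains models with variable coefficients. These results hold for all coupling constants. They say that each state eventually consists of a bound state and of finitely many free bosons.

The same models exist at each positive temperature \cite{HK2,KL,GJ}, and thermal scattering theory is one of the stated motivations of \cite{GJ}. Much less is known about their dynamics. The basic problem, which goes back to Robinson \cite{Ro}, is {\em return to equilibrium}: does every normal state converge for large times to the equilibrium state?

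This has been proved for small local perturbations of the free Fermi gas \cite{BM}, for weakly anharmonic oscillators in a Bose field or in a harmonic crystal \cite{M,FL,K}, and for finite systems weakly coupled to a massless field \cite{JP1,BFS,DJ,FM}; see \cite{DJP2} for a recent survey. In \cite{KMS} the coupling is arbitrary but the tunneling is small. Classical systems with a heat bath of Lax--Phillips type are treated at all couplings in \cite{JP2}. For a self-interacting Klein--Gordon field with a space cutoff, the closest result is that of Drago, Faldino and Pinamonti \cite{DFP}, which holds in the sense of formal power series. To our knowledge, return to equilibrium for the space-cutoff $P(\varphi)_2$ model was not known for any $P$ of degree $\geq4$, even for small coupling.

The zero temperature theory does not carry over, for two reasons. First, the Liouvillean is not bounded below and does not control the number operator, so the induction on the energy used in \cite{DG,GP1} has no starting point. Second, the field is massive and can have bound states. One must show that thermal bosons destroy all of them. This is false for quadratic interactions, so the nonlinearity has to be used in an essential way.

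The aim of this paper is to solve this problem for all couplings and all temperatures. We consider the free Klein--Gordon field $\varphi$ of mass $m>0$ on the line, at inverse temperature $0<\beta\leq\infty$, with its von Neumann algebra $\fM$. The free dynamics is perturbed by
\[
V=\int_\rr g(x):\!P(x,\varphi(x))\!:\d x,
\]
where $g\geq0$ decays at infinity and $P$ is of even degree $2n\geq4$. If $\tau^t$ is the interacting dynamics, the {\em asymptotic Weyl operators} are
\[
W^\pm(h)=\slim_{t\to\pm\infty}\tau^t\big(W(\e^{-\i t\omega}h)\big),\qquad \omega=(D^2+m^2)^{\frac12}.
\]

Our main result is that the operators $W^+(h)$ and $W^-(h)$ together {\em generate $\fM$}. It is even enough to use right-moving bosons whose momentum is larger than any given constant. For $\beta<\infty$ we deduce that the Liouvillean is absolutely continuous, apart from a simple eigenvalue at $0$. Return to equilibrium follows. No Fermi Golden Rule condition is needed. For $\beta=\infty$ we deduce that scattering couples all the bound states which appear in the completeness theorem of \cite{DG,GP1}.

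Let us describe the proof. The difference of an outgoing and an incoming field is the integral of $gP'(\varphi)$ against a free solution $u$. We take for $u$ a pulse of width $\delta$ moving along a light ray. Its commutator with a second incoming pulse has a local part, of size $\delta$, which is the integral of $gP''(\varphi)$ along the ray. The nonlocal part is only $O(\delta^{3/2})$, because Wick polynomials are bounded by the $L^{4/3}$ norm of their test function. Repeating this we reach the integral of $g\varphi$ along any ray. We then commute such integrals over two neighboring rays. By causality a point on the later ray only sees one half of the earlier ray, and this produces a new weight along the ray. These weights are enough to separate points. Hence we obtain $\varphi$ on the set $\{g>0\}$, then $V$, and finally all of $\fM$.

The use of asymptotic fields for ergodic questions is due to Robinson \cite{Ro}. Recovering line integrals from high velocity commutators is the idea of Enss and Weder \cite{EW} in inverse scattering. Probing a nonlinearity by several concentrated waves is familiar from inverse problems for classical wave equations \cite{KLU,SS}. Here the unknown is an operator rather than a coefficient.

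We do not prove that for $\beta<\infty$ the outgoing fields {\em alone} generate $\fM$. This stronger form of asymptotic completeness remains open. Our method also gives no rate of convergence to equilibrium.

\subsection{Plan of the paper}

Sect. \ref{aux} contains auxiliary results on measures, KMS vectors, the Klein--Gordon equation and Wick polynomials. The models are defined in Sect. \ref{models}, where we state the known results that we use. Our results are in Sect. \ref{results}.

Asymptotic fields are constructed in Sect. \ref{scatt}. The two commutator estimates on which everything rests are proved in Sect. \ref{comm}. Completeness of the asymptotic fields is shown in Sect. \ref{compl}, and the spectrum of the Liouvillean is studied in Sect. \ref{spec}. Some technical proofs are deferred to the Appendix.

\section{Auxiliary results}\label{aux}

Scalar products $(\cdot|\cdot)$ are linear in the second argument, and $\x=(1+x^2)^{1/2}$.

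\subsection{Measures}

\begin{lemma}\label{riesz}
Let $\mu$ be a complex measure on $\rr$ and $\hat\mu(s)=\int\e^{\i s\lambda}\d\mu(\lambda)$. If $\hat\mu$ is square integrable on $\rr^+$ or on $\rr^-$, then $\mu$ is absolutely continuous.
\end{lemma}
\proof We treat the case of $\rr^+$. Pick $\theta\in L^2(\rr)$ with $\hat\theta=\hat\mu$ on $\rr^+$. Then $(1-\i\lambda)^{-1}(\mu-\theta\d\lambda)$ is a finite measure. Since $(1-\i\lambda)^{-1}=\int_0^\infty\e^{-r+\i r\lambda}\d r$, its Fourier transform vanishes on $\rr^+$. It is absolutely continuous by the theorem of F.~and M.~Riesz. \qed

\subsection{KMS vectors}\label{kms}

Let $\fM$ be a von Neumann algebra with a cyclic and separating unit vector $\Omega$. We denote by $J$ the modular conjugation, by $\e^{-\beta L}$ the modular operator, and we set $\tau^t(A)=\e^{\i tL}A\e^{-\i tL}$. We use three standard facts.

\medskip
{\it (K1)} (Takesaki \cite{T}.) Let $\fN\subset\fM$ be a $\tau$-invariant von Neumann subalgebra and $e$ the projection on $\overline{\fN\Omega}$. Then $e$ commutes with $\fN$, $L$ and $J$, and $e\fM\Omega=\fN\Omega$. In particular $e\fM'\Omega\subset\fM'\Omega$, and $e=\one$ implies $\fN=\fM$.

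\medskip
{\it (K2)} If $X\in\fM$ is entire for $\tau$, set $\hat X=J\tau^{\i\beta/2}(X^*)J\in\fM'$. The map $X\mapsto\hat X$ is linear and
\[
\hat X\Omega=X\Omega,\qquad \widehat{X_1X_2}=\hat X_2\hat X_1,\qquad (\hat X)^*=\hat Y\ \hbox{ for }Y=\tau^{-\i\beta}(X)^*.
\]

{\it (K3)} (\cite[Def. 5.3.1, Prop. 5.3.29]{BR}.) Assume that $\fM$ is a factor. Let $\cA$ be a $\sigma$-weakly dense $*$-subalgebra of entire elements, invariant under $\tau^z$ for $z\in\cc$. If
\[
(\xi|X_1X_2\xi)=(\xi|\tau^{-\i\beta}(X_2)X_1\xi),\qquad X_1,X_2\in\cA,
\]
then $(\xi|A\xi)=\|\xi\|^2(\Omega|A\Omega)$ for all $A\in\fM$.

\subsection{The Klein--Gordon equation}\label{kg}

We set $\ch=L^2(\rr,\d x)$, $\omega=(D^2+m^2)^{1/2}$ and $h_t=\e^{-\i t\omega}h$. With $h\in\ch$ we associate the real solution $u$ of $(\partial_t^2-\partial_x^2+m^2)u=0$ defined by
\begin{equation}\label{hu}
h_t=\omega^{-\frac12}\partial_tu_t-\i\omega^{\frac12}u_t,\qquad u_t=u(t,\cdot).
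\end{equation}
If $h\in\Dom\omega^{1/2}$, the map $t\mapsto u_t\in H^1(\rr)\subset L^\infty(\rr)$ is bounded and continuous. For $\kappa>0$ we set
\[
\ch_0=\{h\in\cS(\rr)\,|\ \hat h=0\hbox{ near }0\},\qquad
\ch_\kappa=\{h\in\cS(\rr)\,|\ \supp\hat h\subset[\kappa,+\infty[\,\}.
\]
Integration by parts in the momentum variable gives, for $h\in\ch_0$, $f\in\cS(\rr)$ and all $k$:
\begin{equation}\label{decay}
|u(t,x)|\leq C_k\x^k\langle t\rangle^{-k},\qquad |(h_t|f)|\leq C_k\langle t\rangle^{-k}.
\end{equation}

{\bf Test functions.} For real functions $w(x)$ and $w(t,x)$ we use the norms
\[
\|w\|_*=\|\x w\|_{L^{4/3}(\rr)},\qquad \tn w\tn=\int_\rr\|w_t\|_*\,\d t.
\]
Note that $\|w\|_{L^1}\leq C\|w\|_*$. A {\em weight} is a real measurable function $b(x)$ such that $\x^kb\in L^\infty$ for all $k$. For a weight $b$ we set
\[
\gamma_b(x)=\int_{-\infty}^xb(y)\d y.
\]
In the sequel $\sigma\in\rr$ labels the light ray $\{t-x=\sigma\}$, and $0<\delta\leq1$. Constants are always independent of $\sigma$ and $\delta$. For each weight $b$ we clearly have
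\begin{equation}\label{strip}
\tn b\,\one_{\{|t-x-\sigma|\leq4\delta\}}\tn\leq C\delta^{\frac34},\qquad
\tn b\,\langle t-x-\sigma\rangle^{-2}\tn\leq C.
\end{equation}

{\bf Pulses.} We fix $\chi\in\coinf(]-1,1[)$ with $\chi\geq0$, $\int\chi=1$, and set
\[
\chi_{\sigma,\delta}(t,x)=\chi\Big(\frac{t-x-\sigma}{\delta}\Big).
\]
The next two lemmas are proved in the Appendix.

\begin{lemma}\label{pulse}
Let $\kappa>0$. There exist $h_{\sigma,\delta}\in\ch_\kappa$ whose associated solutions $u_{\sigma,\delta}$ satisfy
\[
|u_{\sigma,\delta}(t,x)-\chi_{\sigma,\delta}(t,x)|\leq C\delta^{\frac34}\x^2\langle t-x-\sigma\rangle^{-2}.
\]
\end{lemma}

\begin{lemma}\label{retarded}
Let $b$ be a weight and $f=\delta^{-1}b\,\chi_{\sigma-3\delta,\delta}$. Let $v^s$ be the solution of the Klein--Gordon equation with $v^s=0$, $\partial_tv^s=f_s$ at time $s$, and let $v_t=\int_{-\infty}^tv^s_t\,\d s$. Then:

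i) $|v^s(t,x)|\leq C\langle s-\sigma\rangle^{-3}$, hence $|v|\leq C$;

ii) $v(t,x)=0$ if $t-x\leq\sigma-4\delta$;

iii) $|v(t,x)-\frac12\gamma_b(x)|\leq C\delta\x$ if $|t-x-\sigma|\leq\delta$.
\end{lemma}

\subsection{Free fields}

Let $\phi_{\rm F}(f)=2^{-1/2}(a^*(f)+a(f))$ denote the Fock field and $\Omega_0$ the Fock vacuum. For $\beta=\infty$ we set
\[
\cH=\G(\ch),\qquad\phi(h)=\phi_{\rm F}(h),\qquad L_0=\d\G(\omega).
\]
For $\beta<\infty$ we use the Araki--Woods representation \cite{AW}. With $\rho=(\e^{\beta\omega}-1)^{-1}$:
\[
\cH=\G(\ch\oplus\overline\ch),\qquad
\phi(h)=\phi_{\rm F}\big((1+\rho)^{\frac12}h\oplus\overline{\rho^{\frac12}h}\big),\qquad
L_0=\d\G(\omega\oplus-\overline\omega).
\]
In both cases $W(h)=\e^{\i\phi(h)}$, and $\fM$ is the von Neumann algebra generated by the $W(h)$. The free dynamics $\tau_0^t(A)=\e^{\i tL_0}A\e^{-\i tL_0}$ satisfies $\tau_0^t(W(h_t))=W(h)$. If $\beta=\infty$ then $\fM=B(\cH)$. If $\beta<\infty$ then $\fM$ is a factor and $\Omega_0$ is cyclic and separating; we denote by $J$ its modular conjugation.

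For real $w$ the time zero fields are $\varphi(w)=\phi(\omega^{-1/2}w)$ and $\pi(w)=\phi(\i\omega^{1/2}w)$. If $O\subset\rr$ is open, $\cU(O)$ is the abelian von Neumann algebra generated by the $\e^{\i\varphi(w)}$, $w\in\coinf(O)$. Adding the $\e^{\i\pi(w)}$ we obtain the local algebra $\fA(O)$. The following fact is well known.

\begin{lemma}\label{tube}
If $O\neq\emptyset$, the algebras $\tau_0^t(\cU(O))$, $t\in\rr$, generate $\fM$.
\end{lemma}
\proof It suffices to show that the real span of the vectors $\e^{\i t\omega}\omega^{-1/2}w$, $w\in\coinf(O)$ real, is dense in $\ch$. Assume that ${\rm Re}(f|\e^{\i t\omega}\omega^{-1/2}w)=0$ for all $t$, $w$. Since $\omega>0$ we can drop the real part. Hence $\overline{\hat f(k)}\hat w(k)+\overline{\hat f(-k)}\hat w(-k)=0$ for a.e. $k$. Replacing a fixed $w\neq0$ by its small rational translates we get $\overline{\hat f}\hat w=0$ a.e. As $\hat w$ is analytic, $f=0$. \qed

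\subsection{Wick polynomials}

We identify $\cU(\rr)$ with $L^\infty(\mu_0)$, where $\mu_0$ is the Gaussian law of $\varphi$ in the vector $\Omega_0$. By a {\em polynomial} we mean $Q(x,\lambda)=\sum_qc_q(x)\lambda^q$ with real $c_q\in L^\infty(\rr)$. We write $Q'$, $Q^{(l)}$ for its derivatives in $\lambda$, and
\[
Q(w)=\int_\rr w(x):\!Q(x,\varphi(x))\!:\d x,
\]
with Wick ordering relative to $\mu_0$. We refer to \cite{Si} for the standard properties of these random variables.

The covariance $C_\beta(x-y)$ of $\mu_0$ has Fourier transform $\coth(\beta\omega/2)/2\omega$. By the Hausdorff--Young inequality $C_\beta^q\in L^2(\rr)$ for all $q\geq1$. Young's inequality then gives
\[
\Big\|\int w(x):\!\varphi(x)^q\!:\d x\Big\|^2_{L^2(\mu_0)}=q!\iint w(x)w(y)C_\beta^q(x-y)\d x\d y\leq C\|w\|^2_{L^{4/3}}.
\]
By hypercontractivity we obtain
\begin{equation}\label{wick}
\|Q(w)\|_{L^r(\mu_0)}\leq C_{Q,r}\|w\|_*,\qquad r<\infty.
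\end{equation}
We consider $Q(w)$ as a selfadjoint operator affiliated to $\cU(\rr)$. If $w$ vanishes outside an open set $O$, then $Q(w)$ is affiliated to $\cU(O)$. Indeed by (\ref{wick}) we may assume $w$ compactly supported in $O$, and $Q(w)$ is then an $L^2$ limit of polynomials in mollified fields.

Finally let $h\in\Dom\omega^{1/2}$ and let $u$ be as in (\ref{hu}). Conjugation by $W(h_t)$ translates $\varphi$ by $u_t$, so that
\begin{equation}\label{shift}
W(h_t)^*Q(w)W(h_t)=\sum_{l\geq0}\frac1{l!}Q^{(l)}(wu_t^l).
\end{equation}

\section{Space-cutoff $P(\varphi)_2$ models}\label{models}

\subsection{Hypotheses on the interaction}

In the whole paper we assume:

\medskip
{\it (P)} $P(x,\lambda)=\sum_{p=0}^{2n}a_p(x)\lambda^p$, where $n\geq2$, the $a_p$ are real and bounded, and $a_{2n}$ is a positive constant.

\medskip
{\it (G)} $g\geq0$ is a weight, and $\Lambda=\{x\,|\ g(x)>0\}$ is open and not empty.

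\medskip
\noindent We set $V=P(g)$. Condition {\it (G)} allows continuous cutoffs as well as characteristic functions of bounded open intervals. Passing from thermal to vacuum Wick ordering only changes the $a_p$ for $p<2n$, so this choice plays no role.

\subsection{Zero temperature}

Let $\beta=\infty$. The next result is contained in \cite[Thms. 4.1, 5.1]{GP1}, whose hypotheses are satisfied with $a=1$, $c=m^2$ and $M=1$. For constant $a_p$ see also \cite{Ros,DG}.

\begin{theorem}\label{zero}
i) $L_0+V$ is essentially selfadjoint and bounded below on $\Dom L_0\cap\Dom V$. Its closure $H$ has a ground state $\Omega$.

ii) If $N$ is the number operator, then for each $k$ there is $p$ such that $N^k(H+\i)^{-p}$ is bounded.

iii) There are unitary wave operators $\Omega^\pm:\cH_{\rm pp}(H)\otimes\G(\ch)\to\cH$ such that
\[
\slim_{t\to\pm\infty}\e^{\i tH}W(h_t)\e^{-\i tH}=\Omega^\pm(\one\otimes W(h))\Omega^{\pm*}.
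\]
\end{theorem}

To treat all temperatures together, we set in this case
\[
K=L=H,\qquad\tau^t(A)=\e^{\i tH}A\e^{-\i tH},\qquad\cD=\bigcap_p\Dom H^p.
\]

\subsection{Positive temperature}

Let $\beta<\infty$. For polynomials with constant coefficients which are bounded below, and $0\leq g\in L^1\cap L^2$, it is shown in \cite[Sect. 9]{GJ} that
\begin{equation}\label{nelson}
\e^{-tV}\in L^1(\mu_0)\quad\hbox{for all }t>0.
\end{equation}
This remains true under {\it (P)}, {\it (G)} by H\"older's inequality. Indeed for $M>\sup|a_p|$ we have
\[
gP=\sum_{p<2n}\sum_\pm\frac g2\Big(1\pm\frac{a_p}M\Big)\Big(\frac{a_{2n}}{2n}\lambda^{2n}\pm M\lambda^p\Big).
\]
By (\ref{wick}) and (\ref{nelson}) the following result of \cite{KL} and \cite[Sect. 7]{GJ} applies; see also \cite{DJP1}.

\begin{theorem}\label{thermal}
i) $L_0+V$ is essentially selfadjoint on $\Dom L_0\cap\Dom V$. If $K$ is its closure, $\tau^t(A)=\e^{\i tK}A\e^{-\i tK}$ is a group of automorphisms of $\fM$.

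ii) The unit vector $\Omega=c\,\e^{-\beta K/2}\Omega_0$ is well defined, cyclic and separating. It defines a $(\tau,\beta)$-KMS state, and its modular conjugation is $J$.

iii) The Liouvillean $L$, defined by $\e^{\i tL}A\Omega=\tau^t(A)\Omega$, is the closure of $K-JVJ$.

iv) There is a stationary $\beta$-periodic process $(\varphi_s)$ with marginal $\mu_0$ such that
\[
(\Omega|F\Omega)=Z^{-1}\,\mathbb E\big(F(\varphi_0)\,\e^{-\int_0^\beta V(\varphi_s)\d s}\big),\qquad F\in\cU(\rr).
\]
\end{theorem}

From {\it iv)}, (\ref{nelson}) and the Cauchy--Schwarz and Jensen inequalities, we get for $F$ affiliated to $\cU(\rr)$:
\begin{equation}\label{l4}
\|F\Omega\|\leq C\|F\|_{L^4(\mu_0)}.
\end{equation}
In this case we set $\cD=\fM'\Omega$.

\subsection{Heisenberg fields}

From now on $0<\beta\leq\infty$, unless stated otherwise. The space $\cD$ is dense, and $\tau^t(A)=\e^{\i tL}A\e^{-\i tL}$ for $A\in\fM$. Let $\cC$ be the span of the vectors $W(f)\Omega_0$, $f\in\cS(\rr)$. It is dense, contained in $\Dom L_0$ and invariant under $\e^{\i tL_0}$, hence a core for $L_0$. By (\ref{shift}) it is contained in $\Dom V$.

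\begin{lemma}\label{domains}
i) $\Dom K\cap\Dom V\subset\Dom L_0$. On this space $K-V$ is essentially selfadjoint, with closure $L_0$.

ii) $\Omega\in\Dom K$.
\end{lemma}
\proof On $\Dom K\cap\Dom V$ the operator $K-V$ is symmetric and extends $L_{0|\cC}$. This gives {\it i)}. To prove {\it ii)} we may assume $\beta<\infty$. By (\ref{l4}), $\Omega=J\Omega$ belongs to $\Dom V\cap\Dom JVJ$. Moreover $\cC\subset\Dom JVJ$. Since $L\Omega=0$,
\[
(L_0\eta|\Omega)=(\eta|(JVJ-V)\Omega),\qquad\eta\in\cC.
\]
Therefore $\Omega\in\Dom L_0\cap\Dom V\subset\Dom K$. \qed

We set $Q(t,w)=\tau^t(Q(w))$. It is a selfadjoint operator affiliated to $\fM$.

\begin{proposition}\label{basic}
i) Let $\psi\in\cD$ and $\|w\|_*<\infty$. Then $\psi\in\Dom Q(t,w)$, the vector $Q(t,w)\psi$ is continuous in $t$, and
\[
\sup_{t\in\rr}\|Q(t,w)\psi\|\leq C_{Q,\psi}\|w\|_*.
\]
ii) If ${\rm dist}(\supp w_1,\supp w_2)>|t_1-t_2|$, then $Q_1(t_1,w_1)$ and $Q_2(t_2,w_2)$ commute strongly.
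\end{proposition}
\proof If $\beta<\infty$ and $B\in\fM'$, then $Q(t,w)B\Omega=B\e^{\i tL}Q(w)\Omega$, and {\it i)} follows from (\ref{wick}) and (\ref{l4}). If $\beta=\infty$, the usual number estimates for Wick polynomials give $\|Q(w)(N+1)^{-\deg Q/2}\|\leq C\|w\|_*$, and we use Thm. \ref{zero} {\it ii)}. Statement {\it ii)} is the finite speed of propagation \cite{GlJ}. We recall its proof in the Appendix. \qed

If $\tn w\tn<\infty$ we can now define a symmetric operator on $\cD$ by
\begin{equation}\label{smeared}
Q[w]\psi=\int_\rr Q(t,w_t)\psi\,\d t,\qquad\|Q[w]\psi\|\leq C_{Q,\psi}\tn w\tn.
\end{equation}
For $Q(x,\lambda)=\lambda$ we write $\varphi(t,w)$ and $\varphi[w]$.

\section{Results}\label{results}

To state the last assertion below, note that for $\kappa>0$ the decomposition of $\ch$ into momenta $k<\kappa$ and $k\geq\kappa$ gives
\[
\cH_{\rm pp}(H)\otimes\G(\ch)=\cH_\kappa\otimes\G(\overline{\ch_\kappa}^{\,\rm cl}),\qquad
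\cH_\kappa=\cH_{\rm pp}(H)\otimes\G(\ch_\kappa^\perp),
\]
where ${\rm cl}$ denotes the closure.

\begin{theorem}\label{main}
Assume (P), (G) and let $0<\beta\leq\infty$. Then:
\begin{enumerate}
\item The asymptotic Weyl operators
\[
W^\pm(h)=\slim_{t\to\pm\infty}\tau^t(W(h_t)),\qquad h\in\ch_0,
\]
exist, belong to $\fM$ and satisfy the Weyl relations.

\item For each $\kappa>0$, the operators $W^+(h)$ and $W^-(h)$, $h\in\ch_\kappa$, together generate the von Neumann algebra $\fM$.

\item Let $\beta<\infty$. Then ${\rm Ker}\,L=\cc\Omega$, the spectrum of $L$ on $\Omega^\perp$ is purely absolutely continuous, and $L$ is unitarily equivalent to $L_0$. For each normal state $\varrho$ on $\fM$,
\[
\lim_{t\to\pm\infty}\varrho(\tau^t(A))=(\Omega|A\Omega),\qquad A\in\fM.
\]

\item Let $\beta=\infty$, $\kappa>0$, and let $S=\Omega^{+*}\Omega^-$ be the scattering operator. If $B^\pm\in B(\cH_\kappa)$ satisfy $S(B^-\otimes\one)=(B^+\otimes\one)S$, then $B^+=B^-\in\cc\one$.
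\end{enumerate}
\end{theorem}

Statement (1) is proved in Thm. \ref{asym}, statements (2) and (4) in Subsect. \ref{end}, and statement (3) in Sect. \ref{spec}.

Statement (1) is easy. Statement (2) is the heart of the paper. Statement (3) is return to equilibrium. It shows for instance that the free equilibrium state relaxes to the interacting one, and that no non-trivial observable is conserved or periodic in time. Statement (4) shows that $S\neq\one$, and that no non-trivial projection on the space of bound states commutes with $S$.

\begin{remark}
The theorem applies to $P(\lambda)=c\lambda^4$ and to the double well $P(\lambda)=c(\lambda^2-\lambda_0^2)^2$, for all $c>0$ and all $\lambda_0$.
\end{remark}

\begin{remark}
The condition $n\geq2$ cannot be removed. Take $P(\lambda)=-c\lambda^2$ with $c>0$ small. The operator $D^2+m^2-2cg$ has an eigenvalue in $]0,m^2[$. The corresponding mode commutes with all asymptotic fields and oscillates forever, so (2) and (3) fail. By Thm. \ref{main} both hold for $-c\lambda^2+\epsilon\lambda^4$, for every $\epsilon>0$.
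\end{remark}

\section{Scattering theory}\label{scatt}

\subsection{Heisenberg derivatives}

For $h\in\Dom\omega^{1/2}$ we set
\[
U_t(h)=\tau^t(W(h_t)),\qquad\Phi_t(h)=\tau^t(\phi(h_t)).
\]
The next formula is the one behind Cook's method in \cite{HK1,DG,GP1}. Since the domains need some care for $\beta<\infty$, we prove it in the Appendix.

\begin{proposition}\label{duhamel}
Let $h\in\Dom\omega^{1/2}$, with associated solution $u$, and let $\psi\in\cD$. Then
\begin{equation}\label{duh}
U_t(h)\psi-U_s(h)\psi=\i\sum_{l=1}^{2n}\frac1{l!}\int_s^tU_r(h)P^{(l)}(r,gu_r^l)\psi\,\d r.
\end{equation}
\end{proposition}

\subsection{Asymptotic fields}

\begin{theorem}\label{asym}
Let $h\in\ch_0$.

i) The strong limits $W^\pm(h)$ exist, are unitary and belong to $\fM$. For $\psi\in\cD$,
\begin{equation}\label{rate}
\|(W^\pm(h)-U_t(h))\psi\|=O(|t|^{-\infty}),\qquad t\to\pm\infty.
\end{equation}

ii) The $W^\pm(h)$ satisfy the Weyl relations, and $\tau^t(W^\pm(h))=W^\pm(h_{-t})$.

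iii) $W^\pm(\epsilon h)=\e^{\i\epsilon\phi^\pm(h)}$ for selfadjoint operators $\phi^\pm(h)$.

iv) If $\beta<\infty$, then $(\Omega|W^\pm(h)\Omega)=(\Omega_0|W(h)\Omega_0)$.
\end{theorem}
\proof By (\ref{decay}) and Prop. \ref{basic} {\it i)}, the integrand in (\ref{duh}) is $O(|r|^{-\infty})$. This gives the existence of the limits and (\ref{rate}). As $U_t(h)^*=U_t(-h)$, the limits are unitary. Statement {\it ii)} is then immediate. By (\ref{duh}) we have $\|(W^\pm(\epsilon h)-W(\epsilon h))\psi\|=O(\epsilon)$, so the group $\epsilon\mapsto W^\pm(\epsilon h)$ is strongly continuous.

If $\beta<\infty$ then $(\Omega|U_t(h)\Omega)=(\Omega|W(h_t)\Omega)$. The vector $(1+\rho)^{1/2}h_t\oplus\overline{\rho^{1/2}h_t}$ has constant norm and tends weakly to $0$. Hence $W(h_t)$ tends weakly to the scalar $(\Omega_0|W(h)\Omega_0)$, which proves {\it iv)}. \qed

For $h\in\ch_0$ we set $\Phi_{\pm\infty}(h)=\phi^\pm(h)$.

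\begin{proposition}\label{field}
Assume either that $h\in\ch_0$, or that $h_{s_0}=\omega^{-1/2}f$ for some $s_0\in\rr$ and some real, bounded, compactly supported $f$. Then $\cD\subset\Dom\Phi_t(h)$ for all $t$, and on $\cD$:
\begin{equation}\label{yf}
\Phi_t(h)-\Phi_s(h)=\int_s^tP'(r,gu_r)\,\d r.
\end{equation}
If $h\in\ch_0$, the values $s,t=\pm\infty$ are allowed.
\end{proposition}
\proof We replace $h$ by $\epsilon h$ in (\ref{duh}) and divide by $\i\epsilon$. By dominated convergence the right hand side tends to that of (\ref{yf}), applied to $\psi$. So it suffices to know that $\cD\subset\Dom\Phi_s(h)$ for one value of $s$.

In the second case $\Phi_{s_0}(h)=\varphi(s_0,f)$, and we use Prop. \ref{basic}. Let now $h\in\ch_0$. If $\beta=\infty$ we take $s=0$ and use $\cD\subset\Dom N$. If $\beta<\infty$, then $\phi^-(h)$ has a Gaussian law in $\Omega$ by Thm. \ref{asym} {\it iv)}. Since it is affiliated to $\fM$, its domain contains $\fM'\Omega$. \qed

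\section{Commutator estimates}\label{comm}

In this section we fix $\psi,\psi'\in\cD$, on which the constants may depend. If $X,Y$ are symmetric operators defined on $\cD$, we set
\[
c(X,Y)=\i(Y\psi|X\psi')-\i(X\psi|Y\psi').
\]
This is the weak form of $(\psi|\i[Y,X]\psi')$. In this way we never need to apply two unbounded operators in succession. By Prop. \ref{basic},
\begin{equation}\label{crude}
|c(Q_1(t_1,w_1),Q_2(t_2,w_2))|\leq C\|w_1\|_*\|w_2\|_*,
\end{equation}
and the left hand side vanishes if ${\rm dist}(\supp w_1,\supp w_2)>|t_1-t_2|$.

\subsection{Equal time commutators}

\begin{lemma}\label{equal}
Let $h$ be as in Prop. \ref{field}, $t\in\rr$ and $\|w\|_*<\infty$. Then
\[
c(\Phi_t(h),Q(t,w))=(\psi|Q'(t,wu_t)\psi').
\]
\end{lemma}
\proof Applying $\tau^t$ to (\ref{shift}) we obtain
\[
(Q(t,w)\psi|U_t(\epsilon h)\psi')=\sum_l\frac{\epsilon^l}{l!}\big(U_t(-\epsilon h)\psi\big|Q^{(l)}(t,wu_t^l)\psi'\big).
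\]
We differentiate at $\epsilon=0$. \qed

\subsection{Commutators with incoming fields}

\begin{proposition}\label{incoming}
Let $h\in\ch_0$, with associated solution $u$, and let $\tn w\tn<\infty$. Then
\[
\big|c(\phi^-(h),Q[w])-(\psi|Q'[wu]\psi')\big|\leq C\tn gu\tn\,\tn w\tn,
\]
where $C$ is independent of $h$ and $w$.
\end{proposition}
\proof By (\ref{yf}) we have $\phi^-(h)=\Phi_t(h)-\int_{-\infty}^tP'(r,gu_r)\d r$ on $\cD$. Lemma \ref{equal} gives
\[
c(\phi^-(h),Q(t,w_t))=(\psi|Q'(t,w_tu_t)\psi')-\int_{-\infty}^tc(P'(r,gu_r),Q(t,w_t))\,\d r.
\]
We integrate in $t$ and use (\ref{crude}). \qed

\subsection{Commutators between neighboring light rays}

\begin{proposition}\label{rays}
Let $b$ be a weight, $f=\delta^{-1}b\,\chi_{\sigma-3\delta,\delta}$ and $w=g\chi_{\sigma,\delta}$. Then
\[
\Big|c(\varphi[f],Q[w])-\frac12(\psi|Q'[g\gamma_b\chi_{\sigma,\delta}]\psi')\Big|\leq C\delta^{\frac32}.
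\]
\end{proposition}
\proof We have
\[
c(\varphi[f],Q[w])=\iint c(\varphi(s,f_s),Q(t,w_t))\,\d s\,\d t.
\]
If $y\in\supp f_s$ and $x\in\supp w_t$, then $y\geq s-\sigma+2\delta$ and $x\leq t-\sigma+\delta$. For $s\geq t$ this gives $y-x\geq|s-t|+\delta$, so the integrand vanishes.

For $s<t$ we use the solution $v^s$ of Lemma \ref{retarded}. It is associated with the vector $h$ such that $h_s=\omega^{-1/2}f_s$, and $\Phi_s(h)=\varphi(s,f_s)$. By (\ref{yf}) and Lemma \ref{equal},
\[
c(\varphi(s,f_s),Q(t,w_t))=(\psi|Q'(t,w_tv_t^s)\psi')-\int_s^tc(P'(r,gv_r^s),Q(t,w_t))\,\d r.
\]
We integrate over $s<t$. The integrals converge absolutely, by (\ref{crude}), Lemma \ref{retarded} {\it i)} and the bound $\|w_t\|_*\leq C\langle t-\sigma\rangle^{-3}$. We obtain
\begin{equation}\label{two}
c(\varphi[f],Q[w])=(\psi|Q'[wv]\psi')-\iint_{r<t}c(P'(r,gv_r),Q(t,w_t))\,\d r\,\d t.
\end{equation}

Let us estimate the last term. By Lemma \ref{retarded} {\it ii)}, $v(r,z)=0$ if $r-z\leq\sigma-4\delta$. If $r-z\geq\sigma+2\delta$, $r<t$ and $x\in\supp w_t$, then $x-z\geq t-r+\delta$. So this part of $v$ does not contribute either. Hence we can replace $v$ by its restriction to the strip $\{|r-z-\sigma|\leq4\delta\}$. Since $v$ is bounded, (\ref{crude}) and (\ref{strip}) show that the last term in (\ref{two}) is $O(\delta^{3/4}\delta^{3/4})$.

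Finally, Lemma \ref{retarded} {\it iii)} and (\ref{strip}) give $\tn wv-\frac12g\gamma_b\chi_{\sigma,\delta}\tn\leq C\delta^{7/4}$. We conclude using (\ref{smeared}). \qed

\section{Completeness of asymptotic fields}\label{compl}

We fix $\kappa>0$ and denote by $\fN$ the von Neumann algebra generated by the $W^+(h)$, $W^-(h)$, $h\in\ch_\kappa$. It is $\tau$-invariant by Thm. \ref{asym} {\it ii)}. Most of this section is devoted to the following result.

\begin{theorem}\label{proj}
Let $e$ be an orthogonal projection which commutes with $\fN$ and with $L$, and such that $e\cD\subset\cD$. Then $e\in\fM'$.
\end{theorem}

\subsection{Diagonal operators}

We fix such a projection $e$. In Subsects. 7.1--7.3 the letters $\psi$, $\psi'$ denote arbitrary vectors with
\[
\psi\in(\one-e)\cD,\qquad\psi'\in e\cD.
\]

\begin{definition}
A symmetric operator $X$ defined on $\cD$ is {\em diagonal} if $(\psi|X\psi')=0$ for all such $\psi,\psi'$. If $Q$ is a polynomial and $b$ a weight, the pair $(Q,b)$ is {\em visible} if $Q[b(x)F(t-x)]$ is diagonal for all real $F\in\coinf(\rr)$.
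\end{definition}

The vectors $\psi$ are dense in $\Ran(\one-e)$, and the vectors $\psi'$ are dense in $\Ran e$. So a diagonal $X$ satisfies $X\psi\in\Ran(\one-e)$ and $X\psi'\in\Ran e$. Therefore
\begin{equation}\label{diag}
X,Y\hbox{ diagonal}\ \Rightarrow\ c(X,Y)=0.
\end{equation}
Scalars are diagonal. For $h\in\ch_\kappa$ the fields $\phi^\pm(h)$ are diagonal, and by (\ref{yf}) so is
\begin{equation}\label{source}
P'[gu]=\phi^+(h)-\phi^-(h).
\end{equation}

\begin{lemma}\label{average}
Let $j=1$ or $2$. Assume that for all $\psi,\psi'$:
\[
|(\psi|Q[b\chi_{\sigma,\delta}^j]\psi')|\leq C\delta^{\frac32}.
\]
Then $(Q,b)$ is visible.
\end{lemma}
\proof We multiply by $\delta^{-1}F(\sigma)$ and integrate in $\sigma$. This gives
\[
(\psi|Q[bF_\delta(t-x)]\psi')=O(\delta^{\frac12}),\qquad F_\delta=F*\delta^{-1}\chi^j(\delta^{-1}\cdot).
\]
The $F_\delta$ are supported in a fixed compact set and tend uniformly to $(\int\chi^j)F$. By (\ref{smeared}) we can let $\delta\to0$. \qed

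\subsection{Derivatives of the polynomial}

\begin{proposition}\label{derivatives}
The pairs $(P^{(l)},g)$ are visible for $2\leq l\leq2n-1$.
\end{proposition}
\proof Let $h=h_{\sigma,\delta}$ and $u=u_{\sigma,\delta}$ be as in Lemma \ref{pulse}. We prove by induction on $l\geq1$ that $(P^{(l+1)},g)$ is visible. Set $w=gu$ if $l=1$ and $w=g\chi_{\sigma,\delta}$ if $l\geq2$. Then $P^{(l)}[w]$ is diagonal, by (\ref{source}) if $l=1$ and by the induction hypothesis otherwise.

In both cases Lemma \ref{pulse} and (\ref{strip}) give
\[
\tn gu\tn+\tn w\tn\leq C\delta^{\frac34},\qquad\tn wu-g\chi^2_{\sigma,\delta}\tn\leq C\delta^{\frac32}.
\]
By (\ref{diag}) we have $c(\phi^-(h),P^{(l)}[w])=0$. It follows from Prop. \ref{incoming} and (\ref{smeared}) that
\[
|(\psi|P^{(l+1)}[g\chi^2_{\sigma,\delta}]\psi')|\leq C\delta^{\frac32}.
\]
We conclude by Lemma \ref{average}. \qed

\subsection{Linear fields}

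We note that
\begin{equation}\label{linear}
P^{(2n-1)}(x,\lambda)=(2n)!\,a_{2n}\lambda+(2n-1)!\,a_{2n-1}(x).
\end{equation}
Since scalars are diagonal, $(P^{(2n-1)},b)$ is visible if and only if $(\lambda,b)$ is visible.

\begin{proposition}\label{weights}
The pairs $(\lambda,g\gamma_g^k)$ are visible for all integers $k\geq0$.
\end{proposition}
\proof For $k=0$ this follows from Prop. \ref{derivatives}. Assume that $(\lambda,b)$ is visible for $b=g\gamma_g^k$. Set $Q=P^{(2n-2)}$. Since $n\geq2$, the pair $(Q,g)$ is visible by Prop. \ref{derivatives}. So both operators $\varphi[f]$ and $Q[w]$ in Prop. \ref{rays} are diagonal, and by (\ref{diag}):
\[
|(\psi|P^{(2n-1)}[g\gamma_b\chi_{\sigma,\delta}]\psi')|\leq C\delta^{\frac32}.
\]
By Lemma \ref{average} and (\ref{linear}), $(\lambda,g\gamma_b)$ is visible. It remains to note that $\gamma_b=(k+1)^{-1}\gamma_g^{k+1}$. \qed

\begin{proposition}\label{local}
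For each real $w\in\coinf(\Lambda)$, the operator $\varphi(w)$ is diagonal.
\end{proposition}
\proof The functional $f\mapsto(\psi|\varphi[f]\psi')$ is continuous for $\tn\cdot\tn$. Hence it equals $\iint Rf\,\d t\,\d x$ for a function $R(t,x)$ with $\x^{-1}R\in L^\infty(\rr_t;L^4(\rr_x))$. For $F\in\coinf(\rr)$ set $R_F(x)=\int R(t,x)F(t-x)\d t$. Then $gR_F\in L^1(\rr)$, and by Prop. \ref{weights}:
\[
\int gR_F\,\gamma_g^k\,\d x=0,\qquad k\geq0.
\]
The image of the measure $gR_F\d x$ under the bounded function $\gamma_g$ has vanishing moments, so it is zero. For each $x_0$, the set $\{\gamma_g\leq\gamma_g(x_0)\}$ differs from $]-\infty,x_0]$ by a set on which $g=0$ a.e. Therefore $\int_{-\infty}^{x_0}gR_F\d x=0$ for all $x_0$, and $R_F=0$ a.e. on $\Lambda$.

As $F$ is arbitrary, $R=0$ a.e. on $\rr\times\Lambda$. So for $w\in\coinf(\Lambda)$ the continuous function $t\mapsto(\psi|\varphi(t,w)\psi')$ vanishes identically. \qed

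\subsection{End of the proofs}\label{end}

\noindent{\bf Proof of Thm. \ref{proj}.} Let $X=\varphi(w)$ with $w\in\coinf(\Lambda)$ real. We first show that $e$ commutes with $\e^{\i X}$.

Let $\beta<\infty$. By (\ref{l4}) the vectors of $\cD$ are entire for $X$. Let $\psi'\in e\cD$ and assume that $X^k\psi'\in\Ran e$. By Prop. \ref{local},
\[
(\psi|X^{k+1}\psi')=(X\psi|X^k\psi')=0,\qquad\psi\in(\one-e)\cD.
\]
By induction $X^k\psi'\in\Ran e$ for all $k$. Hence $\e^{\pm\i X}$ preserve $\Ran e$.

Let $\beta=\infty$. By Thm. \ref{zero} {\it i)} applied to $2g$, the operator $L_0+2V$ is bounded below. Therefore $N\leq C(H+C)$, and $X$ is $H$-bounded. The identity $eX=Xe$, valid on $\cD$ by Prop. \ref{local}, thus extends to $\Dom H$. This space contains $\cC$, which is invariant under $\e^{\i sX}$ and hence a core for $X$. So $e$ commutes with $\e^{\i X}$.

Consider now the von Neumann algebra $\fP=\fM\cap\{e\}'$. It is $\tau$-invariant, and we have just shown that it contains $\cU(\Lambda)$. Since $g$ vanishes outside $\Lambda$, it contains the operators $\e^{\i sV}$. By Lemma \ref{domains} {\it i)} and the Trotter formula,
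\[
\e^{\i tL_0}=\slim_{k\to\infty}\big(\e^{\i tK/k}\e^{-\i tV/k}\big)^k.
\]
Hence $\fP$ is also invariant under the {\em free} dynamics $\tau_0$. By Lemma \ref{tube}, $\fP=\fM$. \qed

\noindent{\bf Proof of Thm. \ref{main} (2).} Let $e$ be the projection on $\overline{\fN\Omega}$. It commutes with $\fN$ and $L$, and $e\cD\subset\cD$. For $\beta<\infty$ this is {\it (K1)}, and for $\beta=\infty$ it is clear. By Thm. \ref{proj}, $e\in\fM'$. Since $e\Omega=\Omega$ and $\Omega$ is cyclic for $\fM$, we get $e=\one$. If $\beta<\infty$ we conclude by {\it (K1)}.

Let $\beta=\infty$. We recall Araki's argument \cite{Ar} showing that $\fN'$ commutes with $H$. For $A\in\fN$ and $B\in\fN'$, the function
\[
t\mapsto(\Omega|\tau^t(A)B\Omega)=(\Omega|B\tau^t(A)\Omega)
\]
has only negative and also only positive frequencies, so it is constant. As $\Omega$ is cyclic for $\fN$, it follows that $\tau^t(B)\Omega=B\Omega$, and then that $\tau^t(B)=B$. So Thm. \ref{proj} applies to every projection in $\fN'$, and $\fN'=\cc\one$. \qed

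\noindent{\bf Proof of Thm. \ref{main} (4).} The operator
\[
\Omega^-(B^-\otimes\one)\Omega^{-*}=\Omega^+(B^+\otimes\one)\Omega^{+*}
\]
commutes with $\fN$ by Thm. \ref{zero} {\it iii)}. By (2) it is a scalar. \qed

\section{Spectral analysis of the Liouvillean}\label{spec}

In this section $\beta<\infty$. We denote by $\cH_{\rm s}$ the singular subspace of $L$, that is the sum of its pure point and singular continuous subspaces. Let $\cA_0$ be the set of operators
\[
X=\int_\rr\e^{-\alpha(r-z)^2}\tau^r(W^\pm(h))\,\d r,\qquad\alpha>0,\ z\in\cc,\ h\in\ch_0,
\]
and let $\cA$ be the algebra generated by $\cA_0$. It is a $*$-algebra of entire elements, invariant under $\tau^z$ for $z\in\cc$. By Thm. \ref{main} (2) it is $\sigma$-weakly dense in $\fM$.

\subsection{Singular vectors}

The next proposition corresponds to the inclusion of the bound states in the asymptotic vacua at zero temperature.

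\begin{proposition}\label{vacua}
If $\xi\in\cH_{\rm s}$ and $X\in\cA$, then $X\xi=\hat X\xi$.
\end{proposition}
\proof By {\it (K2)} the set of entire $X$ with $X\xi=\hat X\xi$ is an algebra, so we may assume $X\in\cA_0$. We treat the sign $+$; for the sign $-$ one lets $s\to-\infty$ below. Let $A=W(f)$ with $f\in\cS(\rr)$, and let $B\in\fM'$. We claim that
\begin{equation}\label{abel}
|(B\Omega|[W^+(h),\tau^s(A)]\Omega)|\leq C_k\|B\|s^{-k},\qquad s\geq1,\ k\geq0.
\end{equation}
Write $W^+(h)=U_s(h)+R_s$. By the Weyl relations and (\ref{decay}),
\[
\|[U_s(h),\tau^s(A)]\|=\|[W(h_s),W(f)]\|\leq|(h_s|f)|=O(s^{-\infty}).
\]
Since $B$ commutes with $R_s$,
\[
|(B\Omega|[R_s,\tau^s(A)]\Omega)|\leq\|B\|\big(\|R_s^*\Omega\|+\|R_s\Omega\|\big).
\]
This is $O(s^{-\infty})$ by (\ref{rate}) applied to $\pm h$, which proves (\ref{abel}).

Replacing $W^+(h)$ by $\tau^r(W^+(h))$ in (\ref{abel}) amounts to replacing $s$ by $s-r$ and $B$ by $\e^{-\i rL}B\e^{\i rL}\in\fM'$. We integrate in $r$ against the Gaussian, and set $\zeta=(X-\hat X)^*B\Omega$. Using $\hat X\in\fM'$ and $\hat X\Omega=X\Omega$ we get
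\[
(\zeta|\e^{\i sL}A\Omega)=(B\Omega|[X,\tau^s(A)]\Omega)=O(s^{-\infty}),\qquad s\to+\infty.
\]
By Lemma \ref{riesz} the spectral measure of $L$ for the pair $(\zeta,A\Omega)$ is absolutely continuous. So the component of $\zeta$ in $\cH_{\rm s}$ is orthogonal to $A\Omega$. These vectors are total, hence $\zeta\perp\cH_{\rm s}$. This means that $(B\Omega|(X-\hat X)\xi)=0$ for all $B\in\fM'$. \qed

\subsection{Return to equilibrium}

\noindent{\bf Proof of Thm. \ref{main} (3).} Let $\xi\in\cH_{\rm s}$, $X_1,X_2\in\cA$ and $Y=\tau^{-\i\beta}(X_2)^*\in\cA$. By Prop. \ref{vacua} and {\it (K2)},
\[
(\xi|X_1X_2\xi)=(\xi|X_1\hat X_2\xi)=(\hat Y\xi|X_1\xi)=(Y\xi|X_1\xi)=(\xi|\tau^{-\i\beta}(X_2)X_1\xi).
\]
Since $\fM$ is a factor, {\it (K3)} gives $(\xi|A\xi)=\|\xi\|^2(\Omega|A\Omega)$ for $A\in\fM$. As $\Omega\in\cH_{\rm s}$, we obtain by polarization
\[
(\xi|A\Omega)=(\xi|\Omega)(\Omega|A\Omega),\qquad A\in\fM.
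\]
Hence $\xi\in\cc\Omega$. We have shown that $\cH_{\rm s}=\cc\Omega$.

By Thm. \ref{asym} {\it ii)} and {\it iv)}, the map $W(h)\Omega_0\mapsto W^+(h)\Omega$, $h\in\ch_0$, extends to an isometry which intertwines $L_0$ and $L$. On $\Omega_0^\perp$ the operator $L_0$ is absolutely continuous, with infinite multiplicity on the whole line, as one sees on the sector $\ch\otimes\overline\ch$. So the same is true of $L$ on $\Omega^\perp$. Since $\cH$ is separable, $L$ and $L_0$ are unitarily equivalent.

By the Riemann--Lebesgue lemma $\e^{\i tL}$ tends weakly to $|\Omega)(\Omega|$. For $A\in\fM$ and $B\in\fM'$ this gives
\[
(B\Omega|\tau^t(A)B\Omega)=(B^*B\Omega|\e^{\i tL}A\Omega)\to\|B\Omega\|^2(\Omega|A\Omega).
\]
Each normal state on $\fM$ is a vector state, and $\fM'\Omega$ is dense. This completes the proof. \qed

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{pulse}}

Let $\nu_0=(\kappa^2+m^2)^{1/2}$. Pick an even $\zeta\in C^\infty(\rr)$, real, equal to $0$ for $|\nu|\leq\nu_0$ and to $1$ for $|\nu|\geq2\nu_0$. With $k(\nu)=\nu(1-m^2\nu^{-2})^{1/2}$ and $\hat\chi(\nu)=\int\chi(s)\e^{-\i\nu s}\d s$, we set
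\[
u_{\sigma,\delta}(t,x)=\frac\delta{2\pi}\int\hat\chi(\delta\nu)\zeta(\nu)\,\e^{\i\nu(t-\sigma)-\i k(\nu)x}\,\d\nu.
\]
This is a real solution of the Klein--Gordon equation. Only negative $\nu$ contribute to the vector $h$ in (\ref{hu}), and they have momentum $-k(\nu)\geq\kappa$. Hence $h\in\ch_\kappa$. Moreover
\[
(u_{\sigma,\delta}-\chi_{\sigma,\delta})(t,x)=\frac\delta{2\pi}\int\hat\chi(\delta\nu)\,\theta(\nu,x)\,\e^{\i\nu(t-x-\sigma)}\,\d\nu,\qquad\theta=\zeta(\nu)\e^{\i(\nu-k(\nu))x}-1.
\]
On $\supp\zeta$ the function $\nu-k(\nu)$ is a symbol of order $-1$. Therefore
\[
|\partial_\nu^j(\hat\chi(\delta\nu)\theta(\nu,x))|\leq C\x^2\langle\nu\rangle^{-1}\langle\delta\nu\rangle^{-1},\qquad0\leq j\leq2.
\]
We integrate by parts twice and use $\int\langle\nu\rangle^{-1}\langle\delta\nu\rangle^{-1}\d\nu\leq C\delta^{-1/4}$. \qed

\subsection{Proof of Lemma \ref{retarded}}

For $t\geq s$ we have
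\[
v^s(t,x)=\frac12\int_{|x-y|<t-s}J_0\Big(m\sqrt{(t-s)^2-(x-y)^2}\Big)f(s,y)\,\d y,
\]
and $v^s$ is odd in $t-s$. The Bessel function satisfies $|J_0|\leq1$ and $|J_0(z)-1|\leq z^2/4$. Hence $|v^s|\leq\frac12\|f_s\|_{L^1}\leq C\langle s-\sigma\rangle^{-3}$, which is {\it i)}. In the integral we have $t-x>s-y\geq\sigma-4\delta$, which gives {\it ii)}.

Let now $|t-x-\sigma|\leq\delta$ and $(s,y)\in\supp f$. Then $\alpha=(t-x)-(s-y)$ belongs to $[\delta,5\delta]$. The condition $|x-y|<t-s$ becomes $y<x+\alpha/2$, and
\[
(t-s)^2-(x-y)^2=\alpha(\alpha+2(x-y)).
\]
Replacing $J_0$ by $1$ thus produces an error $O(\delta\x)$ in $v(t,x)$. Replacing the condition $y<x+\alpha/2$ by $y<x$ produces an error $O(\delta\|b\|_\infty)$. Since $\int f(s,y)\d s=b(y)$, what remains is $\frac12\gamma_b(x)$. \qed

\subsection{Proof of Prop. \ref{basic} ii)}

Let $O_r=\{x\,|\ {\rm dist}(x,O)<r\}$. Finite speed of propagation for the Klein--Gordon equation gives $\tau_0^t(\fA(O))\subset\fA(O_{|t|+\epsilon})$ for all $\epsilon>0$. Write $V=V_1+V_2$, where $V_1=P(g\one_{O_{\epsilon/2}})$. Then $V_1$ is affiliated to $\cU(O_\epsilon)$ and $V_2$ commutes with $\fA(O)$. So $\e^{\i sV}\fA(O)\e^{-\i sV}\subset\fA(O_\epsilon)$ for all $s$ and all $\epsilon>0$. The Trotter formula for $K$ now yields
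\[
\tau^t(\fA(O))\subset\fA(O_{|t|+\epsilon}),\qquad\epsilon>0.
\]
The operators $Q_i(w_i)$ are affiliated to the algebras of arbitrarily small neighborhoods of $\supp w_i$, and algebras of disjoint open sets commute. The claim follows. \qed

\subsection{Proof of Prop. \ref{duhamel}}

If $\beta<\infty$ it suffices to take $\psi=\Omega$, since both sides of (\ref{duh}) commute with $\fM'$. Set $\psi_t=\e^{-\i tK}\psi$. We claim that $\psi_t\in\cD\cap\Dom K$. This is clear if $\beta=\infty$. If $\beta<\infty$ it follows from Lemma \ref{domains} {\it ii)} and from $\psi_t=\e^{-\i tK}\e^{\i tL}\Omega$, because $\e^{-\i tK}\e^{\i tL}\in\fM'$.

By Lemma \ref{domains} {\it i)}, $\psi_t\in\Dom L_0$. So $\e^{\i tL_0}\psi_t$ is of class $C^1$, with derivative $-\i\e^{\i tL_0}V\psi_t$. We set
\[
\eta_t=W(h_t)\psi_t=\e^{-\i tL_0}W(h)\e^{\i tL_0}\psi_t,\qquad
\theta_t=\sum_{l=1}^{2n}\frac1{l!}W(h_t)P^{(l)}(gu_t^l)\psi_t.
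\]
By Prop. \ref{basic} {\it i)}, $\theta_t$ is continuous in $t$. By (\ref{shift}), $\eta_t\in\Dom V$ and $V\eta_t=W(h_t)V\psi_t+\theta_t$. For $\xi\in\Dom L_0\cap\Dom V$ we obtain
\[
\frac{\d}{\d t}(\xi|\eta_t)=-\i(L_0\xi|\eta_t)-\i(\xi|W(h_t)V\psi_t)=-\i(K\xi|\eta_t)+\i(\xi|\theta_t).
\]
These vectors $\xi$ form a core for $K$, so the integrated form of this identity holds for all $\xi\in\Dom K$. It follows that
\[
\e^{\i tK}\eta_t-\e^{\i sK}\eta_s=\i\int_s^t\e^{\i rK}\theta_r\,\d r,
\]
which is (\ref{duh}). \qed

\end{document}
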